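\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}
\def\X{\mathscr X}\def\M{\mathscr M}\def\V{\mathcal V}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
{\Large\bf Action--angle variables and the correspondence principle\\[2pt] for the spin Calogero--Moser system at infinity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We integrate the classical limit of the bosonic spin Calogero--Sutherland system for any number $s$ of spin states. A real analytic symplectomorphism of $L^2(\T,\C^s)$ onto $\ell^2$ makes the Hamiltonian quadratic in the actions, which are read off from the Gelfand--Tsetlin minors of the Yangian. The matrices which invert this map, taken at the Bohr--Sommerfeld values of the actions, give the exact form factors of the quantum spin densities. We deduce that the quantum eigenstates converge to the invariant measures on the Liouville tori, together with all dynamical correlation functions of the spin densities.
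\end{abstract}

\section{Introduction}
The Calogero--Sutherland (CS) model of $N$ bosons with $s$ spin states has a Yangian symmetry \cite{BGHP}, and the Gelfand--Tsetlin subalgebra of the Yangian singles out an orthogonal eigenbasis \cite{TU,U}. With infinitely many particles the model turns into a field theory. For $s=1$ this theory was constructed by M.~Nazarov and E.~Sklyanin \cite{NS} and by A.~Sergeev and A.~Veselov \cite{SV}, and its classical limit is the Benjamin--Ono equation. For general $s$ it was constructed by S.~Khoroshkin, M.~Matushko and E.~Sklyanin \cite{KMS}. Their classical limit is a multicomponent system with a Lax pair and with integrals inherited from the quantum determinant. For $s\ge2$ these integrals do not form a complete set. One would like to integrate this system, and to know whether its motions describe the quantum eigenstates.

Much is known in the scalar case. P.~G\'erard and T.~Kappeler \cite{GK} found global action--angle variables for the Benjamin--Ono equation, and with P.~Topalov they proved their analyticity \cite{GKT}. A.~Moll \cite{Moll} showed that the corresponding Bohr--Sommerfeld rule is exact after a renormalization. A.~Abanov, E.~Bettelheim and P.~Wiegmann \cite{ABW} rewrote the scalar hydrodynamics as a nonlocal Schr\"odinger equation, whose Lax and Hamiltonian structures were studied in \cite{GL,KMV}. For this equation R.~Badreddine \cite{B} has recently constructed a homeomorphism of the Hardy space onto $\ell^2$ which linearizes the flow. Its Cauchy problem outside the Hardy space is treated in \cite{CFL}. For several components, R.~Sun \cite{Sun} found a Lax pair and an explicit solution formula in the Hardy space. To our knowledge, action--angle variables have not been found for any $s\ge2$.

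Here we answer both questions for all $s$. We show that a real form of the system of \cite{KMS} is, in a moving frame and up to a phase, the chiral sector of the equation
\begin{equation}\label{NLS}
i\partial_tv_a=-\partial_x^2v_a+\sum_b v_b\,|D|(\bar v_bv_a)+\tfrac14(\rho^2-M^2)v_a,\qquad \rho=\sum_a|v_a|^2,
\end{equation}
where $M$ is the mean value of $\rho$. Theorem \ref{main} gives global analytic action--angle variables for \eqref{NLS} on the whole scaling-critical space $L^2(\T,\C^s)$, with no chirality or smallness assumption. The system is superintegrable: the Yangian generators separate the orbits of the torus generated by the Hamiltonians. Theorem \ref{exact} shows that the quantum model, at any $N$ and any positive coupling, is solved by the same formulas. Theorem \ref{limit} is the correspondence principle for its eigenstates.

The Lax operator supplies only one action out of every $s$, and its commutation relation with the shift contains a term of rank $s$. We split this term and obtain an infinite chain of rank one perturbations, in which the shift acts as a translation. This periodicity keeps all eigenvalues at distance at least $1$ from each other. So the collisions which make the usual Gelfand--Tsetlin system \cite{GS} singular never occur. Outside the Hardy space there is a second difficulty: the Lax operator is not semibounded, and the inverse problem needs a completeness theorem (Lemma \ref{rec}).

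We take from \cite{GK,B} the idea of fixing the phases of eigenvectors by positive overlaps and of recovering the field from the shift operator. An abstract operator model and a virial argument also appear in \cite{B}. For the spectral theory of the scalar quantum Lax operator see \cite{NS,MM}.

\section{The spin CS model and its classical limit}
\subsection{The quantum model}
Spins are numbered by $a=0,\dots,s-1$, and the coupling is $\beta>0$. Let $\M_N$ be the space of Laurent polynomials in $z_1,\dots,z_N$ with values in $(\C^s)^{\otimes N}$, invariant under simultaneous permutations of variables and spins. The scalar product is the integral over $|z_1|=\dots=|z_N|=1$ with the weight $\prod_{i<k}|z_i-z_k|^{2\beta}$. Let $K_{ik}$ exchange $z_i$ and $z_k$, and put
$$
D_i=z_i\frac{\partial}{\partial z_i}+\beta\sum_{k\ne i}\frac{z_i}{z_i-z_k}(1-K_{ik}),\qquad d_i=D_i+\beta\sum_{k<i}K_{ik}.
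$$
The Hamiltonian, the Yangian generators \cite{BGHP,KMS} and the modes of the spin densities are
\begin{gather*}
H=\sum_i\Big(d_i-\beta\frac{N-1}2\Big)^2-\beta^2\frac{N(N^2-1)}{12},\\
T^{ab}(\lambda)=\delta_{ab}+\beta\sum_i\frac{E^{ab}_i}{\lambda+D_i},\qquad \hat\rho^{\,ab}_p=\beta\sum_iE_i^{ab}z_i^p ,
\end{gather*}
where $E_i^{ab}$ is the matrix unit acting on the $i$-th spin.

We use the following facts on nonsymmetric Jack polynomials \cite{O,KS}. The $d_i$ commute, are symmetric operators, and generate with the $K_{ik}$ the degenerate affine Hecke algebra. Scalar Laurent polynomials have an orthogonal basis $\mathsf E_k$, $k\in\Z^N$. Its coefficients are real and continuous in $\beta\ge0$, and $\mathsf E_k=z^k$ at $\beta=0$. Finally,
\begin{gather}
d_i\mathsf E_k=\big(k_i+\beta\,\#\{p:k_p<k_i\}+\beta\,\#\{p<i:k_p=k_i\}\big)\mathsf E_k,\label{jack1}\\
\mathsf E_{(k_N+1,k_1,\dots,k_{N-1})}(z_1,\dots,z_N)=z_1\mathsf E_k(z_2,\dots,z_N,z_1).\label{jack2}
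\end{gather}

\subsection{The classical system}
On $\T=\R/2\pi\Z$ we write $z=e^{ix}$ and $D=-i\partial_x$, and $S$ is multiplication by $z$. The sign $\int$ without limits is the mean value, $\la f,g\ra=\int f\bar g$ and $fg^*=\la\,\cdot\,,g\ra f$. We denote by $f^+$, $f^-$, $\Pi f$ the parts of $f$ with Fourier modes $n\ge1$, $n\le0$, $n\ge0$ respectively, and put $\partial^{-1}f=\sum_{n\neq0}\hat f(n)z^n/(in)$.

The phase space is $\X=L^2(\T,\C^s)$ with the form $\omega(\xi,\xi')=2\im\la\xi,\xi'\ra$. The same formula defines $\omega$ on $\ell^2=\ell^2(\Z)$. Hamiltonian vector fields are defined by $dF=\omega(\,\cdot\,,X_F)$. Put $\mathcal P=\la Dv,v\ra$. Equation \eqref{NLS} has the Hamiltonian
$$
\mathcal E=\|Dv\|^2+\mathcal Q+\frac1{12}\int(\rho^3-M^3),\qquad \mathcal Q=\frac12\sum_{a,b}\big\||D|^{1/2}(\bar v_av_b)\big\|^2 .
$$
As in the scalar case \cite{GL,KMV}, it is convenient to use a second chart,
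$$u=v\exp\big(-\tfrac i2\partial^{-1}\rho\big).$$
Since $\partial^{-1}:L^1\to L^\infty$ is bounded, $v\mapsto u$ is a real analytic diffeomorphism of $\X$, tangent to the identity at $0$. It preserves the products $\bar v_av_b$, the Sobolev spaces $H^k$, $k\ge1$, and their bounded subsets. Substitution gives, in the chart $u$,
\begin{equation}\label{form}
\omega(\xi,\xi')=2\im\la\xi,\xi'\ra-\int d\rho(\xi)\,\partial^{-1}d\rho(\xi'),\qquad d\rho(\xi)=2\re(\bar u\cdot\xi).
\end{equation}
The Lax operator and the classical Yangian matrix are
$$
Lf=Df+\sum_au_a(\bar u_af)^+,\qquad t^{ab}(\lambda)=\delta_{ab}+\la(\lambda+L)^{-1}u_b,u_a\ra .
$$
The self-adjoint realization of $L$ is given in Section 3.2.

The system of \cite[Section 4]{KMS} is written in terms of series $\varphi_a^-$ in $z^{-1}$ and invertible series $\V_a$ in $z$. The modes of $\varphi^-_a$ are conjugate to those of $\log\V_a$, so the Liouville form is $\Theta=\sum_a\int\varphi_a^-\,d\log\V_a$. With $\varphi_a^+=D\log\V_a$ and $X_{ab}=\varphi_a^-\V_b/\V_a$, its Hamiltonian and Lax operator are
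\begin{gather}
\mathcal H=\sum_a\int\varphi_a^-\big((\varphi_a^+)^2+D\varphi_a^+\big)+\sum_{a,b}\int\varphi_a^-\varphi_b^-\varphi_a^++\sum_{a>b}\int X_{ab}|D|X_{ba},\label{HKMS}\\
\mathcal Lf=Df+\sum_a\V_a(\varphi_a^-\V_a^{-1}f)^+,\notag
\end{gather}
where $f$ is a power series in $z$.

\begin{Prop}\label{real}
Let all $u_a$ be holomorphic and without zeros near the closed unit disc. Put $\chi=i\partial^{-1}\rho^+$, $\V_a=e^\chi u_a$ and $\varphi_a^-=(|u_a|^2)^-$. Then
$$d\Theta=-i\omega,\qquad \mathcal H=\mathcal E+M\mathcal P,\qquad \mathcal L=e^\chi Le^{-\chi},$$
and $t^{ab}(\lambda)=\delta_{ab}+\int\varphi_a^-\V_a^{-1}(\lambda+\mathcal L)^{-1}\V_b$ as series in $\lambda^{-1}$.
\end{Prop}
The calculation is in Appendix A.1. Thus this real form of the system of \cite{KMS} extends to the \emph{chiral sector} $\{u=\Pi u\}$, and further to all of $\X$. Theorem \ref{limit} will show that it is the real form selected by the quantum scalar product.

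\section{Action--angle variables}
We combine a mode $n\in\Z$ and a spin $a$ into one index $j=sn+a$. To $\zeta\in\ell^2$ we attach the numbers
\begin{equation}\label{data}
\gamma_j=|\zeta_j|^2,\quad \ell_j=\sum_{i<j}\gamma_i,\quad \lambda_{j,n}=n+\ell_{j+sn},\quad
\kappa_j=\prod_{n\ne0}\Big(1+\frac{\gamma_{j+sn}}{\lambda_{j,n}-\ell_j}\Big),
\end{equation}
and also
$$I_n=\sum_{a=0}^{s-1}\gamma_{sn+a},\qquad \mathcal N(\gamma)=\sum_nn^2I_n+\frac12\sum_{n,k}|n-k|\,I_nI_k .$$
Let $\mathfrak h^k$ be the space of $\zeta$ with $\sum(1+n^2)^kI_n<\infty$.

\begin{Th}\label{main}
For every $s\geq1$ there is a real analytic diffeomorphism $\Phi:v\mapsto\zeta$ of $\X$ onto $\ell^2$ with the following properties.

{\rm(a)} $\Phi^*\omega=\omega$, $\ \|v_a\|^2=\sum_n\gamma_{sn+a}$, and $d\Phi(0)$ is the Fourier transform, $\zeta_{sn+a}=\hat v_a(n)$.

{\rm(b)} The principal minors of the Yangian matrix are
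\begin{equation}\label{minors}
\det\big(t^{bc}(\lambda)\big)_{0\le b,c<a}=\prod_{n\in\Z}\frac{\lambda+\lambda_{a,n}}{\lambda+\lambda_{0,n}},\qquad a=1,\dots,s.
\end{equation}

{\rm(c)} For each integer $k\ge1$, $\Phi$ maps $H^k$ onto $\mathfrak h^k$, and bounded sets correspond to bounded sets. On $H^1$ we have $\mathcal E=\mathcal N(\gamma)$ and $\mathcal P=\sum nI_n$.

{\rm(d)} The chiral sector is given by $\zeta_j=0$ for $j<0$. The Hamiltonian \eqref{HKMS} equals $\sum_n n^2I_n+\sum_{n,k}\max(n,k)I_nI_k$.
\end{Th}
In particular the minors are in involution, and the level sets of the actions $\gamma_j$ are compact tori $\mathcal T_\gamma=\{\zeta_j=\sqrt{\gamma_j}\,e^{i\theta_j}\}$. For $s=1$ and $u=\Pi u$ the map $\Phi$ is the one of \cite{B}. The proof takes the rest of this section. We work in the chart $u$ unless stated otherwise.

\subsection{Rank one perturbations}
Let $A$ be self-adjoint with compact resolvent and eigenvalues $\mu_n$. Number the eigenvalues $\mu_n'$ of $A'=A+ww^*$ by continuity along $A+\tau ww^*$. Krein's formulas for the spectral shift (see \cite{Si}) state that
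\begin{equation}\label{krein}
\mu_n'\ge\mu_n,\qquad \sum_n(\mu_n'-\mu_n)=\|w\|^2,\qquad 1+\la(A-\lambda)^{-1}w,w\ra=\prod_n\frac{\mu'_n-\lambda}{\mu_n-\lambda}.
\end{equation}

\begin{Lemma}\label{rank1}
Let $Af_n=\mu_nf_n$, where $(f_n)$ is an orthonormal basis indexed by a subset of $\Z$. Let $\mu_n'=\mu_n+g_n$, where $g_n\ge0$, $g=\sum g_n<\infty$ and $\mu_n'+1\le\mu_k$ for $n<k$. Then the numbers
$$\varkappa_n=\prod_{k\ne n}\frac{\mu_k'-\mu_n}{\mu_k-\mu_n},\qquad \varkappa_n'=\prod_{k\ne n}\frac{\mu_k-\mu'_n}{\mu'_k-\mu'_n}$$
lie in $[e^{-g},e^g]$. The operator $A'=A+ww^*$ has the eigenvalues $\mu_n'$ if and only if $\la w,f_n\ra=\sqrt{\varkappa_n}\,\zeta_n$ with $|\zeta_n|^2=g_n$. In this case $A'$ has a unique orthonormal eigenbasis with $\la f_n,f_n'\ra>0$, and
\begin{gather}
\la f_n,f_n'\ra=\sqrt{\varkappa_n\varkappa'_n},\qquad \la f_n,f_k'\ra=\frac{\sqrt{\varkappa_n\varkappa_k'}\ \bar\zeta_n\zeta_k}{\mu_k'-\mu_n}\quad(n\ne k),\label{cauchy}\\
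\big\|(A'-\lambda)^{-1}-(A-\lambda)^{-1}\big\|_{\rm tr}\le\sum_n\int_{\mu_n}^{\mu_n'}\frac{dy}{|y-\lambda|^2}\qquad(\lambda\notin\R).\label{trace}
\end{gather}
\end{Lemma}
\begin{proof}
The $k$-th factor of each product lies between $(1+g_k)^{-1}$ and $1+g_k$. Partial fractions for finite products and dominated convergence give
$$\Delta(\lambda):=\prod_n\frac{\mu'_n-\lambda}{\mu_n-\lambda}=1+\sum_n\frac{\varkappa_ng_n}{\mu_n-\lambda}.$$
So the condition on $w$ is necessary by \eqref{krein}. If it holds, the eigenvalues of $A'$ are the zeros of $\Delta$ and the $\mu_k$ with $g_k=0$, and they are simple. For $g_k=0$ take $f_k'=f_k$. For $g_k>0$ take $f'_k=\sqrt{\varkappa_k'}\,\bar\zeta_k(\mu_k'-A)^{-1}w$, which is a unit vector because $\|(\mu'_k-A)^{-1}w\|^2=\Delta'(\mu'_k)=1/(\varkappa_k'g_k)$. This gives \eqref{cauchy}. The difference of the resolvents has rank one. For $\im\lambda>0$ its norm is
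$$\frac{\|(A-\lambda)^{-1}w\|^2}{|\Delta|}=\frac{\im\Delta}{|\Delta|\im\lambda}\le\frac{\arg\Delta}{\im\lambda},$$
which is the right side of \eqref{trace}. For $\im\lambda<0$ take adjoints.
\end{proof}

The numbers $\mu_n=\lambda_{j,n}$, $\mu_n'=\lambda_{j+1,n}$ from \eqref{data} satisfy these assumptions, with $g_n=\gamma_{j+sn}$ and $\varkappa_n=\kappa_{j+sn}$. For $j=a$ and nonnegative $\zeta$ we denote the matrix \eqref{cauchy} by $C^a_{nk}(\gamma)$. Its entries are continuous in $\gamma\in\ell^1$, $\gamma\ge0$.

\subsection{The chain of Lax operators}
For $u\in\X$ put $w_{sn+a}=z^{-n}u_a$. By Parseval's identity, $Wc=\sum c_jw_j$ and $W^*f=(\la f,w_j\ra)_j$ are operators $W:\ell^2\to L^1$ and $W^*:L^\infty\to\ell^2$ of norm at most $\|u\|$. On the Banach space $AC$ of absolutely continuous functions $W^*$ is compact, by Helly's theorem and dominated convergence. Let $P_j$ be the projection of $\ell^2$ onto the coordinates $i<j$, and set
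$$L_j=D+V_j:AC\to L^1,\qquad V_j=WP_jW^*=\sum_{i<j}w_iw_i^*.$$
Then $L_0=L$. The $V_j$ are compact and converge in norm as $j\to\pm\infty$, with $V_{-\infty}=0$.

Thus $L_j-\lambda$ is Fredholm of index zero. Since $\la L_jf,f\ra$ is real, it is invertible for $\lambda\notin\R$. Hence $L_j$ is self-adjoint on $\{f\in AC:L_jf\in L^2\}$ and has compact resolvent. Off its spectrum, $R_j(\lambda)=(L_j-\lambda)^{-1}$ is bounded from $L^1$ to $AC$. The basic relations are
\begin{equation}\label{chain}
L_{j+1}=L_j+w_jw_j^*,\qquad S^{-1}L_jS=L_{j+s}+1,\qquad S^{-1}w_j=w_{j+s}.
\end{equation}
They give $S^{-1}L_jS\ge L_j+1$, so the spectrum is unbounded in both directions. The family $L_j+\tau w_jw_j^*$ is norm resolvent continuous on the contractible set $\X\times[0,1]$. Its eigenvalues, counted with multiplicity, therefore have a unique continuous nondecreasing numbering by $n\in\Z$ which equals $n$ at $u=0$. Let $\lambda_{j,n}$ be the $n$-th eigenvalue of $L_j$, and put $\ell_j=\lambda_{j,0}$, $\gamma_j=\ell_{j+1}-\ell_j$. The next lemma shows that this agrees with \eqref{data}.

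\begin{Lemma}\label{spec}
We have $\lambda_{j,n}=n+\ell_{j+sn}$, $\ \gamma_j\ge0$, $\ \sum_n\gamma_{sn+a}=\|u_a\|^2$ and $\ell_j=\sum_{i<j}\gamma_i$. In particular
\begin{equation}\label{gap}
\lambda_{j,n}\le\lambda_{j+1,n}\le\lambda_{j,n+1}-1 .
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{chain} and the uniqueness of the numbering, $\lambda_{j,n+1}=\lambda_{j+s,n}+1$. This gives the first claim, and \eqref{krein} gives the next two. As $j\to-\infty$, $L_j(\tau u)\to D$ uniformly in $\tau\in[0,1]$, so $\ell_j\to0$. This gives the fourth claim. Finally \eqref{gap} follows from the monotonicity of $\ell_j$.
\end{proof}

\begin{Lemma}\label{an}
There are unique unit vectors $h_j$ such that $L_jh_j=\ell_jh_j$, $\la h_j,h_{j+1}\ra>0$, and $h_j\to1$ in $L^2$ as $j\to-\infty$. The formula
\begin{equation}\label{Phi}
\zeta_j=\frac{\la w_j,h_j\ra}{\sqrt{\kappa_j}}
\end{equation}
defines a real analytic map $\Phi:\X\to\ell^2$ with $|\zeta_j|^2=\gamma_j$. Its differential at $0$ is the Fourier transform.
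\end{Lemma}
\begin{proof}
Fix $u^0$ and treat $u$ and $\bar u$ as independent complex variables near $(u^0,\bar u^0)$. Let $\Gamma_j$ be the circle with diameter $[\ell_j(u^0)-\frac12,\ell_{j+1}(u^0)+\frac12]$. By \eqref{gap}, at $u^0$ it has distance at least $\frac12$ from the spectra of $L_j$ and $L_{j+1}$, and it encloses only their eigenvalues $\ell_j$ and $\ell_{j+1}$.

Consider the operators $L_k(u^0)-\lambda:AC\to L^1$ with $j\in\Z$, $k\in\{j,j+1\}$, $\lambda\in\Gamma_j$. Since $V_j$ and $\ell_j$ converge as $j\to\pm\infty$, this set has compact closure. The distance bound passes to the limits, so the closure consists of invertible operators. The $V_k$ are bilinear in $(u,\bar u)$ with bounds independent of $k$. Hence there is one complex neighbourhood $\mathcal U$ on which all these $R_k(\lambda):L^1\to AC$ are holomorphic and uniformly bounded.

The operator $R=(D-i)^{-1}$ has a bounded integral kernel. Therefore $RW$, $W^*R$ and $W^*RW$ are Hilbert--Schmidt, with norms bounded on $\mathcal U$. The identities
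$$R_k(\lambda)=R-R_k(\lambda)(V_k+i-\lambda)R=R-R(V_k+i-\lambda)R_k(\lambda)$$
show that, for the above $k$ and $\lambda$, the vector $R_k(\lambda)w_j$ and the functional $w_j^*R_k(\lambda)$ have $L^2$ norms at most $C\epsilon_j$, where
$$\epsilon_j=\|Rw_j\|+\|W^*Rw_j\|+\|w_j^*R\|+\|w_j^*RW\|,\qquad \sum_j\epsilon_j^2\le C\ \text{ on }\mathcal U.$$
So $R_{j+1}-R_j=-R_{j+1}w_jw_j^*R_j$ has trace norm at most $C\epsilon_j^2$ on $\Gamma_j$. Integration over $\Gamma_j$ extends holomorphically the spectral projections $Q_j$, $Q_{j+1}$ belonging to $\ell_j$, $\ell_{j+1}$, as well as $\gamma_j=-\frac1{2\pi i}\oint\lambda\tr(R_{j+1}-R_j)\,d\lambda$. We obtain
\begin{equation}\label{sums}
\sum_j\Big(\|Q_{j+1}-Q_j\|_{\rm tr}+|\gamma_j|+\|Q_jw_j\|^2\Big)\le C\quad\text{on }\mathcal U.
\end{equation}
It follows that the products
$$p_j=(1+Q_j-Q_{j-1})(1+Q_{j-1}-Q_{j-2})\cdots 1,\qquad \nu_j=\prod_{k<j}\tr Q_{k+1}Q_k$$
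converge, and are holomorphic and uniformly bounded on $\mathcal U$. Here the operators in $p_j$ are applied to the constant function $1$. The same holds for the functional $p_j^*$, given by the product in the opposite order.

At real points, $Q_k1\to1$ as $k\to-\infty$ implies $p_j=\lim_kQ_jQ_{j-1}\cdots Q_k1$. Hence $p_{j+1}=Q_{j+1}p_j$ and $\|p_j\|^2=\nu_j$. The factors of $\nu_j$ are positive by Lemma \ref{rank1}, so $\inf\nu_j>0$ by \eqref{sums}. Thus $h_j=p_j/\sqrt{\nu_j}$ are the required vectors. They are unique, since positivity leaves only a common phase. Lemma \ref{rank1} also gives $|\zeta_j|^2=\gamma_j$.

A bounded map into $\ell^1$ or $\ell^2$ with holomorphic coordinates is holomorphic. So $\gamma:\mathcal U\to\ell^1$ is holomorphic. After shrinking $\mathcal U$, the denominators in \eqref{data} have modulus at least $\frac12$. The functions $\nu_j\kappa_j$ are then holomorphic and uniformly bounded, hence equicontinuous, and at $u^0$ they have a positive lower bound. On a smaller neighbourhood $\zeta_j=(\nu_j\kappa_j)^{-1/2}p_j^*Q_jw_j$ is therefore holomorphic, and $\zeta$ is bounded in $\ell^2$ by \eqref{sums}. This proves analyticity. At $u=0$ we have $h_j=1$ and $\kappa_j=1$, which gives $d\Phi(0)$.
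\end{proof}

By \eqref{chain} the vectors $f_{a,n}=S^nh_{sn+a}$, $n\in\Z$, form an eigenbasis of $L_a$ for $0\le a\le s$. For $a<s$ they satisfy
\begin{equation}\label{bases}
u_a=\sum_n\sqrt{\kappa_{sn+a}}\,\zeta_{sn+a}f_{a,n},\qquad \la f_{a,n},f_{a+1,n}\ra>0,\qquad Sf_{s,n}=f_{0,n+1}.
\end{equation}
Multiplication of $u$ by a unimodular constant leaves all $L_j$ and $f_{a,n}$ unchanged, and multiplies $\zeta$ by this constant.

\subsection{Reconstruction of the field}
We now read \eqref{bases} backwards. Let $\zeta\in\ell^2$ be arbitrary and $M=\|\zeta\|^2$. In a fixed Hilbert space with orthonormal basis $f_{0,n}$ put $A_0f_{0,n}=\lambda_{0,n}f_{0,n}$. For $a=0,\dots,s-1$ define successively
$$b_a=\sum_n\sqrt{\kappa_{sn+a}}\,\zeta_{sn+a}f_{a,n},\qquad A_{a+1}=A_a+b_ab_a^*,$$
and let $f_{a+1,n}$ be the eigenbasis of $A_{a+1}$ given by Lemma \ref{rank1}. Define a unitary operator by $Uf_{s,n}=f_{0,n+1}$. Then $U^{-1}A_0U=A_s+1$. Extend these objects to all $j\in\Z$ by
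$$A_{j+s}=U^{-1}A_jU-1,\qquad b_{j+s}=U^{-1}b_j,\qquad e_{sn+a}=U^{-n}f_{a,n}.$$
For every $j$ the operator $A_j$ has the eigenvalues $\lambda_{j,n}$, and $A_{j+1}=A_j+b_jb_j^*$, $A_je_j=\ell_je_j$, $\la e_j,e_{j+1}\ra>0$. We call this collection the \emph{model} of $\zeta$.

\begin{Lemma}\label{rec}
The limit $e=\lim_{j\to-\infty}e_j$ exists, and $(U^ne)_{n\in\Z}$ is an orthonormal basis. The map
\begin{equation}\label{Psi}
\Psi:\ell^2\to\X,\qquad \Psi(\zeta)_a=\sum_n\la b_a,U^ne\ra\,z^n
\end{equation}
is continuous, and $\Psi(\Phi(u))=u$.
\end{Lemma}
\begin{proof}
Summation of \eqref{trace} along the chain gives
\begin{equation}\label{tele}
\sum_{i<j}\big\|(A_{i+1}-\lambda)^{-1}-(A_i-\lambda)^{-1}\big\|_{\rm tr}\le\sum_n\int_n^{n+\ell_{j+sn}}\frac{dy}{|y-\lambda|^2}\le\frac{\pi(M+1)}{|\im\lambda|},
\end{equation}
because a point belongs to at most $M+1$ of these intervals. For $\ell_j\le\frac14$ integrate the first inequality over $|\lambda|=\frac12$. By positivity of the overlaps, $\|e_{i+1}-e_i\|\le\sqrt2\,\|e_{i+1}e_{i+1}^*-e_ie_i^*\|$. Thus
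\begin{equation}\label{tail}
\sum_{i<j}\|e_{i+1}-e_i\|\le C\sum_n\frac{\ell_{j+sn}}{1+n^2}.
\end{equation}
The right side tends to zero as $j\to-\infty$, uniformly on compact subsets of $\ell^2$. So $e$ exists.

By \eqref{tele} the resolvents $(A_j-\lambda)^{-1}$ converge in trace norm to compact operators $\mathcal R(\lambda)$ as $j\to-\infty$. These satisfy the resolvent identity, $\mathcal R(\lambda)^*=\mathcal R(\bar\lambda)$, and $\mathcal R(\lambda)=U^{-1}\mathcal R(\lambda+1)U$. Their common kernel $\mathcal K$ is therefore invariant under $U$. We claim that $\mathcal K=0$. If $g_1,\dots,g_d\in\mathcal K$ are orthonormal, then by \eqref{tele}
$$d=\lim_{y\to\infty}y\,\Big|\sum_k\big\la\big((A_0-iy)^{-1}-\mathcal R(iy)\big)g_k,g_k\big\ra\Big|\le\pi(M+1).$$
So $\mathcal K$ is finite-dimensional. If $\mathcal K\neq0$, then $U$ has an eigenvector $g$. Write $U^{-1}A_0U=A_0+B$, where $B=1+\sum_{a=0}^{s-1}b_ab_a^*$. The resolvents of $A_0$ and $A_0+B$ have the same expectation in $g$, so
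$$\la(A_0-iy)^{-1}B(A_0+B-iy)^{-1}g,g\ra=0.$$
Multiplying by $y^2$ and letting $y\to\infty$ we get $\la Bg,g\ra=0$, which contradicts $B\ge1$.

Hence $\mathcal R$ is the resolvent of a self-adjoint operator $A_{-\infty}$, the norm resolvent limit of the $A_j$. Since $\lambda_{j,n}\to n$, its spectrum is $\Z$ and is simple. We have $A_{-\infty}e=0$ and $A_{-\infty}U=U(A_{-\infty}+1)$. So $(U^ne)$ is an orthonormal basis, and $\|\Psi(\zeta)_a\|^2=\|b_a\|^2=\sum_n\gamma_{sn+a}$.

The unitary matrices \eqref{cauchy} have entries continuous in $\zeta$, so they and their adjoints are strongly continuous. Hence $b_a$, $e_j$ and, by \eqref{tail}, $e$ are continuous in $\zeta$, and $U^{\pm1}$ are strongly continuous. So the Fourier coefficients and the norm of $\Psi(\zeta)$ are continuous, and $\Psi$ is continuous.

If $\zeta=\Phi(u)$, then by \eqref{bases} the model is unitarily equivalent to $(L_j,w_j,h_j,S)$, with $e$ corresponding to $1$. Then \eqref{Psi} is the Fourier series of $u_a$.
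\end{proof}

Consequently $\Phi$ is injective. Its image is closed: if $\Phi(u^k)\to\zeta$, then $u^k\to\Psi(\zeta)$ and $\zeta=\Phi(\Psi(\zeta))$.

\subsection{The symplectic form}
\begin{Lemma}\label{symp}
$\Phi^*\omega=\omega$.
\end{Lemma}
\begin{proof}
By the inverse function theorem, $\Psi$ is analytic and inverse to $\Phi$ on a ball $\mathcal B$ centred at $0$. As $\Phi$ and the form \eqref{form} are analytic, it suffices to prove $\Psi^*\omega=\omega$ on $\mathcal B$. By continuity we may restrict to the sequences supported in a fixed finite set.

Let $\zeta\in\mathcal B$ be such a sequence, $u=\Psi(\zeta)$, $h=h_0$ and $Q=hh^*$. Let $\zeta^\tau$ be obtained by multiplying all $\zeta_j$, $j\ge0$, by $e^{-i\tau}$. Its model is realized by the same $L_0,\dots,L_s$ and $u_a$, with $f_{a,n}$ replaced by $e^{i\tau}f_{a,n}$ for $n\ge0$. The operator $U$ then becomes $e^{i\tau Q}S$. For all large $N$ we have $e=e_{-sN}=U^Nf_{0,-N}$ and $f_{0,-N}=z^{-N}$. Hence the $k$-th Fourier coefficient of $\Psi(\zeta^\tau)_a$ is $\la u_a,(e^{i\tau Q}S)^{k+N}z^{-N}\ra$. Its derivative at $\tau=0$ is
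$$-i\sum_{p=0}^{k+N-1}\la S^pQS^{-p}u_a,z^k\ra.$$
Since $h$ is bounded, we may let $N\to\infty$, and find
$$X:=\frac d{d\tau}\Psi(\zeta^\tau)\Big|_{\tau=0}=-ih\alpha,\qquad \alpha=\Pi(\bar hu).$$

Put $\eta=\bar hu-\alpha$. The eigenvalue equation reads $Dh+u\cdot\bar\eta=\ell_0h$. It gives
$$\partial_x|h|^2=2\im(\alpha\cdot\bar\eta)=d\rho(X),\qquad\text{so}\qquad\partial^{-1}d\rho(X)=|h|^2-1 .$$
First order perturbation theory applied to $\ell_0=\la Dh,h\ra+\|\eta\|^2$ gives $d\ell_0(\xi)=2\re\la\xi,h\eta\ra$. Therefore, by \eqref{form},
$$\omega(\xi,X)=2\re\la\xi,\,h\alpha-|h|^2u+u\ra=2\re\la\xi,\,u-h\eta\ra=d(M-\ell_0)(\xi).$$
In $\ell^2$ the same function $M-\ell_0=\sum_{j\ge0}|\zeta_j|^2$ generates the rotation $\zeta^\tau$. So the generator of this rotation lies in the kernel of the closed form $\vartheta=\Psi^*\omega-\omega$.

The unitary map $u\mapsto(w_J,\dots,w_{J+s-1})$ preserves $\rho$, hence $\omega$, and it shifts the index of $w_j$, $L_j$, $h_j$ and $\zeta_j$ by $J$. So the same conclusion holds for the rotation of the $\zeta_j$ with $j\ge J$. Taking differences, every $\partial/\partial\theta_j$ lies in the kernel of $\vartheta$. By Cartan's formula $\vartheta$ is invariant under all rotations.

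For real $\zeta$ the model is real, so $u$ has real Fourier coefficients and $\rho$ is even. Both terms of \eqref{form} vanish on this real subspace, hence so does $\vartheta$. At a point with positive coordinates the tangent space is spanned by the real directions and the $\partial/\partial\theta_j$, so $\vartheta=0$ there. Invariance and continuity give $\vartheta=0$ everywhere.
\end{proof}

In the chart $v$, the identity $2\|\xi\|^2=\omega(i\xi,\xi)$ and Lemma \ref{symp} give $\|\xi\|\le\|d\Phi\|\,\|d\Phi\,\xi\|$. The set where $d\Phi$ is invertible is open and contains $0$. By this inequality it is also closed. Thus $\Phi$ is everywhere a local diffeomorphism. Its image is open and closed, so $\Phi$ is an analytic diffeomorphism onto $\ell^2$. This proves Theorem \ref{main}(a).

\subsection{Hamiltonians}
\begin{proof}[Proof of Theorem \ref{main}(b)--(d)]
The minor in (b) is the perturbation determinant of the pair $L_a$, $L_0$. It is the product of the determinants \eqref{krein} of the first $a$ steps of the chain, which gives \eqref{minors}.

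We have $0\le\lambda_{a,n}-n\le M$ and $e^{-M}\le\kappa_j\le e^M$. So by \eqref{bases}, $\zeta\in\mathfrak h^k$ if and only if $u_a\in\Dom L_a^k$ for all $a$, and the corresponding norms are equivalent for bounded $M$. If $u\in L^\infty$, then $V_a$ is bounded on $L^2$ and $\Dom L_a=H^1$. If $u\in H^{k-1}$, $k\ge2$, then $V_a$ is bounded on $H^p$ for $0\le p\le k-1$. So $\Dom L_a^k=H^k$, with constants controlled by $\|u\|_{H^{k-1}}$. Since both $H^1$ and $\Dom L_a$ lie in $L^\infty$, induction gives $\Phi(H^k)=\mathfrak h^k$, and $\Phi$ maps bounded sets to bounded sets.

The formulas for $\mathcal P$ and $\mathcal E$ follow by expanding \eqref{minors} at infinity, see Appendix A.2. They give $\|Dv\|^2\le\mathcal N(\gamma)$. So bounded sets of $\mathfrak h^1$ come from bounded sets of $H^1$, and the same induction extends this to all $k$.

If $u=\Pi u$, then $L_0(\tau u)1=0$ for $\tau\in[0,1]$. By continuity and \eqref{gap}, $\ell_0=0$, that is, $\zeta_j=0$ for $j<0$. Conversely, if these $\zeta_j$ vanish, then $h_j=1$ for $j\le0$, and $\hat u_a(n)=\la w_{sn+a},1\ra=0$ for $n<0$. The formula for $\mathcal H$ follows from (c) and Proposition \ref{real}.
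\end{proof}

\begin{Cor}\label{flow}
The formulas
\begin{equation}\label{rot}
\zeta_{sn+a}(t)=e^{-it\varpi_n}\zeta_{sn+a},\qquad \varpi_n=n^2+\sum_k\big(|n-k|-|k|\big)I_k,
\end{equation}
define a continuous flow $v(t)$ on $\X$ with almost periodic trajectories. For smooth data, $e^{-ict}v(t)$ with $c=\sum|k|I_k$ is the unique smooth solution of \eqref{NLS}. All its Sobolev norms are bounded uniformly in $t\in\R$.
\end{Cor}
\begin{proof}
Each $\varpi_n$ is continuous on $\ell^2$, and $\Phi^{-1}$ is continuous on the compact torus $\mathcal T_\gamma$. This gives the first claim. For smooth $v$ and $\xi$ the increment $\Phi(v+\tau\xi)-\Phi(v)$ is $O(\tau)$ in $\ell^2$ and bounded in $\mathfrak h^3$. So the square of its $\mathfrak h^1$ norm is $o(\tau)$, and the chain rule applies to $\mathcal E=\mathcal N$. By (a), $d\Phi$ sends the vector field of \eqref{NLS} to $\big(-i(\varpi_n+c)\zeta_{sn+a}\big)$ at all smooth points. The remaining claims follow from (c).
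\end{proof}

The Hamiltonians contained in $\det t(\lambda)$ depend only on the $I_n$. Hence they are invariant under the group $\prod_{n\in\Z}U(s)$, which acts symplectically by rotating each vector $(\zeta_{sn+a})_a\in\C^s$. The next corollary says that the Yangian supplies all integrals of this hierarchy.

\begin{Cor}
Two fields have the same matrix $t(\lambda)$ if and only if $\zeta'_{sn+a}=c_n\zeta_{sn+a}$ with $|c_n|=1$. Thus the matrices $t(\lambda)$ with a given determinant are parametrized by $\prod_{n:\,I_n>0}\C\mathbb P^{s-1}$.
\end{Cor}
\begin{proof}
Such a rotation only multiplies the $f_{a,n}$ in the model by $\bar c_n$, keeping $A_0$ and the $b_a$. So it preserves $t$. Conversely, let $t=t'$. The zeros and poles of $\det t$ determine the disjoint intervals $[\lambda_{0,n},\lambda_{s,n}]$ with $I_n>0$. The index $n$ is the left end of the interval minus the total length of the preceding ones. So $I=I'$, and $L$, $L'$ have the same spectrum. The residues of $t$ determine the vectors $(\la u_a,f_{0,n}\ra)_a$ up to phases $c_n$. The unitary map $f_{0,n}\mapsto c_nf_{0,n}'$ then sends $u_a$ to $u_a'$ and $L_a$ to $L'_a$, hence $f_{a,n}$ to $c_nf'_{a,n}$. Now use \eqref{bases}.
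\end{proof}

\section{Quantum eigenstates and Liouville tori}
\subsection{Exact quantization}
Consider the subspace of $\M_N$ with $N_a$ particles of spin $a$. Ordering the particles by spin, we identify it isometrically with the scalar Laurent polynomials symmetric in consecutive blocks of $N_0,\dots,N_{s-1}$ variables.

Let $m=(m_j)_{j\in\Z}$ be nonnegative integers with $\sum_nm_{sn+a}=N_a$, and write $|m|=\sum m_j$. Let $\mathscr J_m$ be the span of those $\mathsf E_k$ for which $k$ has $m_{sn+a}$ entries equal to $n$ in block $a$. By \eqref{jack1} it is a joint eigenspace of the blockwise symmetric polynomials in the $d_i$. These polynomials commute with permutations within the blocks, so such permutations preserve $\mathscr J_m$. The dimension of the space of invariants is the trace of the averaging operator. It is continuous in $\beta$, hence equals $1$, as it does at $\beta=0$. Let $\psi_m$ be the real invariant unit vector which is continuous in $\beta\ge0$ and has nonnegative coefficients at $\beta=0$. The $\psi_m$ with $|m|=N$ form an orthonormal basis of $\M_N$.

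Let $\M_N^\bullet$ be the analogous space in which one of the $N$ variables, denoted by $z$, is marked: it carries no spin and is not symmetrized. For $0\le a\le s$, insert $z$ as a separate block after the blocks $0,\dots,a-1$. The same construction gives an orthonormal basis $\phi^a_{m,n}$ of $\M_N^\bullet$. Here $n$ is the entry of $k$ at $z$, and $m$, with $|m|=N-1$, describes the other particles. In this position the operator $d_i$ of the marked variable is
$$\hat L_a=D_z+\beta\sum_{i\text{ in blocks }<a}K_{zi},\qquad\text{and}\qquad \hat L_a\phi^a_{m,n}=\lambda_{a,n}(\beta m)\,\phi^a_{m,n}$$
by \eqref{jack1}. Here and below the quantities \eqref{data} are regarded as functions of $\gamma$.

Let $\iota_a:\M_N\to\M_N^\bullet$ mark one variable of block $a$ and multiply by $\sqrt{\beta N_a}$. Equivalently, $\iota_a$ is $\sqrt{\beta N}$ times the component in which the first particle has spin $a$. Its adjoint is a multiple of symmetrization, so $\iota_a\iota_a^*=\beta\big(1+\sum_{i\text{ in block }a}K_{zi}\big)$. Therefore
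\begin{equation}\label{qchain}
\hat L_{a+1}+\beta=\hat L_a+\iota_a\iota_a^*,\qquad \hat\rho_p^{\,ab}=\iota_a^*z^p\iota_b,\qquad T^{ab}(\lambda)=\delta_{ab}+\iota_a^*(\lambda+\hat L_0)^{-1}\iota_b .
\end{equation}
Let $\delta_j$ denote the $j$-th unit sequence.

\begin{Th}\label{exact}
Let $\beta>0$, $|m|=N$ and $\gamma=\beta m$. Then $H\psi_m=\beta^{-1}\mathcal N(\gamma)\psi_m$, and the principal quantum minors of $T(\lambda)$ act on $\psi_m$ by the classical values \eqref{minors}. Moreover, with $j=sn+a$ and $j'=sn'+a$,
\begin{align}
\iota_a\psi_m&=\sum_n\sqrt{\kappa_j\gamma_j}\ \phi^a_{m-\delta_j,\,n},\label{q1}\\
\phi^a_{m-\delta_j,\,n}&=\sum_{n'}C^a_{nn'}(\gamma)\,\phi^{a+1}_{m-\delta_{j'},\,n'}\qquad(m_j>0),\label{q2}\\
z\,\phi^s_{m',\,n}&=\phi^0_{m',\,n+1}\qquad(|m'|=N-1).\label{q3}
\end{align}
\end{Th}
The eigenvalues are known \cite{BGHP,TU}. The theorem identifies them with the values of the classical integrals on the Bohr--Sommerfeld tori $\gamma_j\in\beta\Z_{\ge0}$, with one state for each torus. Formulas \eqref{q1}--\eqref{q3} are \eqref{bases} and \eqref{cauchy}, with $e^{i\theta_j}$ replaced by the shift $m\mapsto m-\delta_j$. By \eqref{qchain} they express every matrix element of every $\hat\rho_p^{\,ab}$ as a finite sum of explicit products.

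\begin{proof}
By \eqref{jack1} the eigenvalue of $H$ on $\mathsf E_k$ is $\sum k_i^2+\beta\sum_{i<p}|k_i-k_p|$, which equals $\beta^{-1}\mathcal N(\gamma)$. Formula \eqref{q3} follows from \eqref{jack2}, since multiplication by $z$ is unitary and respects our normalization.

Mark a variable of block $a$, and let $\mathscr J_m^\bullet$ consist of the elements of $\mathscr J_m$ which are blockwise symmetric in the unmarked variables. As a subspace of $\M_N^\bullet$ it does not depend on which variable was marked, because $\mathscr J_m$ is stable under permutations of the block. Marking the first or the last one, we get two orthonormal bases of $\mathscr J_m^\bullet$:
$$\phi^a_{m-\delta_j,\,n}\qquad\text{and}\qquad\phi^{a+1}_{m-\delta_j,\,n},\qquad j=sn+a,\quad m_j>0 .$$
They diagonalize $\hat L_a$ and $\hat L_{a+1}+\beta$, with eigenvalues $\lambda_{a,n}(\gamma)$ and $\lambda_{a+1,n}(\gamma)$ respectively. The operator $\iota_a^*$ maps $\mathscr J_m^\bullet$ to $\C\psi_m$. So on $\mathscr J_m^\bullet$ we have $\iota_a\iota_a^*=ww^*$ with $w=\iota_a\psi_m$.

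By \eqref{qchain} we are in the situation of Lemma \ref{rank1}. It gives \eqref{q1} and \eqref{q2}, provided that the numbers
$$\beta^{-1/2}\la w,\phi^a_{m-\delta_j,n}\ra\qquad\text{and}\qquad\la\phi^a_{m-\delta_j,n},\phi^{a+1}_{m-\delta_j,n}\ra$$
are positive. They are real and continuous in $\beta\ge0$. They are positive at $\beta=0$, and by Lemma \ref{rank1} they do not vanish for $\beta>0$. So they are positive.

Taking Schur complements in \eqref{qchain}, we find that the diagonal entries of the Gauss decomposition of $T(\lambda)$ are
$$G_a(\lambda)=1+\iota_a^*(\lambda+a\beta+\hat L_a)^{-1}\iota_a.$$
The quantum minor of order $a$ equals $\prod_{b<a}G_b(\lambda-b\beta)$, see \cite[Chapter 1]{Mo}. By \eqref{q1}, $G_b(\lambda-b\beta)$ multiplies $\psi_m$ by
$$1+\sum_n\frac{\kappa_{sn+b}\gamma_{sn+b}}{\lambda+\lambda_{b,n}}=\prod_n\frac{\lambda+\lambda_{b+1,n}}{\lambda+\lambda_{b,n}}.\qedhere$$
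\end{proof}

\subsection{Classical limit of the eigenstates}
Put $\hat\rho_p^{\,ab}(t)=e^{itH}\hat\rho_p^{\,ab}e^{-itH}$. Its classical counterpart is $\rho_p^{ab}(t)=\int z^p\,\bar v_a(t)v_b(t)$, where $v(t)$ is the flow of Corollary \ref{flow}. Fix a nonzero $\gamma\in\ell^1$, $\gamma\geq0$, and let $d\theta$ be the invariant probability measure on $\mathcal T_\gamma$. Let $\Lambda_q$ be the set of finitely supported integer sequences $r$ such that $\sum r_j=q$ and $r_j=0$ whenever $\gamma_j=0$.

\begin{Th}\label{limit}
Let $\beta\to0$ along a sequence, and let $m=m(\beta)$ satisfy $\beta m\to\gamma$ in $\ell^1$. Then for all spins $a_i,b_i$, modes $p_i\in\Z$, times $t_i\in\R$ and all $r\in\Lambda_0$,
$$
\big\la\hat\rho^{\,a_1b_1}_{p_1}(t_1)\cdots\hat\rho^{\,a_kb_k}_{p_k}(t_k)\,\psi_m,\ \psi_{m-r}\big\ra\longrightarrow
\int_{\mathcal T_\gamma}\rho^{a_1b_1}_{p_1}(t_1)\cdots\rho^{a_kb_k}_{p_k}(t_k)\,e^{-ir\cdot\theta}\,d\theta .
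$$
\end{Th}
Here $N=|m|\to\infty$ and $\beta N\to M$. For $r=0$ the theorem says that the eigenstates equidistribute on the Liouville torus. For $r\ne0$ it says that form factors converge to the Fourier coefficients of the classical motion. The torus may have infinite dimension and infinite energy.

\begin{proof}
Regard $u_a$ and $f_{a,n}$ as functions on $\mathcal T_\gamma$ with values in $L^2(\T)$. Let $\mathscr Y_0\subset L^2(\mathcal T_\gamma)$ and $\mathscr Y_1\subset L^2(\mathcal T_\gamma,L^2(\T))$ be the subspaces of functions homogeneous of degree $0$ and $1$ under $\zeta\mapsto c\zeta$, $|c|=1$. We match their orthonormal bases with quantum vectors:
$$e^{ir\cdot\theta}\leftrightarrow\psi_{m-r}\quad(r\in\Lambda_0),\qquad\qquad e^{ir\cdot\theta}f_{a,n}\leftrightarrow\phi^a_{m-r,\,n}\quad(r\in\Lambda_1,\ n\in\Z).$$
For fixed $r$ these vectors exist when $\beta$ is small, since $m_j\to\infty$ wherever $\gamma_j>0$.

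Say that a sequence of vectors in $\M_N$ or $\M_N^\bullet$ \emph{converges} to an element of $\mathscr Y_0$ or $\mathscr Y_1$ if the norms converge and so do the coefficients at matched basis vectors. Equivalently, up to an arbitrarily small error in norm, its terms are eventually the same finite combination of matched basis vectors as the limit. Hence scalar products of convergent sequences converge. Also, to show that uniformly bounded operators act on limits as a given bounded operator, it suffices to check this on basis vectors.

In $\M^\bullet_N$ this notion does not depend on $a$. Indeed, by \eqref{q2}, $\la\phi^a_{m-r,n},\phi^{a+1}_{m-r',n'}\ra$ equals $C^a_{nn'}\big(\beta(m-r+\delta_j)\big)$ if $r'=r-\delta_j+\delta_{j'}$, and is zero otherwise. By \eqref{cauchy} and the continuity of $C^a_{nn'}$, it tends to the scalar product of $e^{ir\cdot\theta}f_{a,n}$ and $e^{ir'\cdot\theta}f_{a+1,n'}$ in $\mathscr Y_1$. All these vectors have norm $1$. So the vectors of the $a$-th basis converge to their partners in the sense defined by the $(a+1)$-th basis, and the two notions coincide.

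We now identify the limits of the operators involved. By \eqref{q3} and \eqref{bases}, the unitary operators $z^{\pm1}$ act on limits as $S^{\pm1}$.

The norms of $\iota_a$ are at most $\sqrt{\beta N}$, which is bounded. By \eqref{q1} and \eqref{bases}, the coefficients of $\iota_a\psi_{m-r}$ tend to those of $e^{ir\cdot\theta}u_a$. Its squared norm $\beta\sum_n(m-r)_{sn+a}$ tends to $\|u_a\|^2$. So $\iota_a$ acts on limits as multiplication by $u_a$. Next,
$$\iota_a^*\phi^a_{m-r,\,n}=\sqrt{\kappa_j\gamma_j}\ \psi_{m-r+\delta_j},$$
with the coefficient taken at $\beta(m-r+\delta_j)$. This converges to $\sqrt{\kappa_j}\,\bar\zeta_je^{ir\cdot\theta}$, also when $\gamma_j=0$. So $\iota_a^*$ acts as $F\mapsto\la F,u_a\ra$. By \eqref{qchain}, $\hat\rho_p^{\,ab}$ acts as multiplication by $\la S^pu_b,u_a\ra=\rho_p^{ab}(0)$.

Finally let $E(m)=\beta^{-1}\mathcal N(\beta m)$. The function $\mathcal N$ is quadratic, and $\sum r_j=0$ for $r\in\Lambda_0$. Hence
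$$E(m)-E(m-r)=\sum_{n,a}r_{sn+a}\,\varpi_n(\beta m)+O(\beta)\longrightarrow\sum_{n,a}r_{sn+a}\,\varpi_n(\gamma).$$
So $e^{it(H-E(m))}$ acts on limits as composition with the flow \eqref{rot}, and $\hat\rho_p^{\,ab}(t)$ acts as multiplication by $\rho_p^{ab}(t)$. Apply the product of these operators to $\psi_m\to1$ and take the scalar product with $\psi_{m-r}\to e^{ir\cdot\theta}$.
\end{proof}

\appendix
\section{Appendix}
In both calculations $u$ is a row vector and $G=u^*u$, that is, $G_{ab}=\bar u_au_b$. Note that $\mathcal Q=\int\tr(G\,DG^+)$. Put
$$\mathcal F=\|Du\|^2+\int\rho\,\bar u\cdot Du+\mathcal Q+\frac13\int\rho^3.$$
The second term is real, and $\|(D+\rho/2)u\|=\|(D+M/2)v\|$. Therefore
\begin{equation}\label{F}
\mathcal F=\mathcal E+M\mathcal P+\frac{M^3}3,\qquad\text{and similarly}\qquad \la Du,u\ra+\frac12\int\rho^2=\mathcal P+\frac{M^2}2 .
\end{equation}

\subsection{Calculations for the real form}
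We prove Proposition \ref{real}. Let $\sigma_a=(|u_a|^2)^+$, so that $\varphi_a^-=|u_a|^2-\sigma_a$. The product of $\sigma_a$ with a holomorphic function has only positive modes, and $D\chi=\rho^+$. Hence
$$\mathcal Lf=Df-\rho^+f+e^\chi\sum_au_a(\bar u_ae^{-\chi}f)^+=e^\chi Le^{-\chi}f.$$
For the same reason $\varphi_a^-$ may be replaced by $|u_a|^2$ in an integral against a holomorphic function. This gives the formula for $t^{ab}$, and $\Theta=\la du,u\ra+\int\rho\,d\chi$. Thus
$$d\Theta(\xi,\xi')=-2i\im\la\xi,\xi'\ra+i\int d\rho(\xi)\,\partial^{-1}d\rho(\xi')=-i\omega(\xi,\xi').$$

Put $Y=\sum_a|u_a|^2\varphi_a^+=\bar u\cdot Du+\rho\rho^+$ and $Z=\sum_a\int\rho\,\sigma_a\varphi_a^+$. The first sum in \eqref{HKMS} is
$$\sum_a\int|u_a|^2\V_a^{-1}D^2\V_a=\|Du\|^2+\int\big(2\rho^+\bar u\cdot Du+\rho D\rho^++\rho(\rho^+)^2\big).$$
The second sum is $\int\rho^-Y-Z$. The third one is $\sum_{a,b}\int X_{ab}^-\,DX^+_{ba}$, since the terms with $a=b$ vanish. We have $X_{ab}=G_{ab}-\sigma_au_b/u_a$, where the last term has only positive modes. So the third sum equals
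$$\mathcal Q-\sum_{a,b}\int|u_a|^2\big(D\sigma_b+\sigma_b(\varphi_a^+-\varphi_b^+)\big)=\mathcal Q-\int\rho D\rho^+-\int\rho^+Y+Z.$$
Adding the three sums we get $\mathcal H=\|Du\|^2+\int\rho\,\bar u\cdot Du+\mathcal Q+\int\rho\rho^+\rho^-$. The identity $3\rho\rho^+\rho^-=\rho^3-(\rho^+)^3-(\rho^-)^3$ now gives $\mathcal H=\mathcal F-M^3/3=\mathcal E+M\mathcal P$.

\subsection{Calculation of the Hamiltonians}
Let $u\in H^1$, so that $u_a\in\Dom L$ and $\zeta\in\mathfrak h^1$. Let $c_0,c_1,c_2$ be the matrices with $(a,b)$ entries $\la u_b,u_a\ra$, $\la Lu_b,u_a\ra$, $\la Lu_b,Lu_a\ra$. By \eqref{minors},
$$\log\det t(-\lambda)=\sum_n\int_{\lambda_{0,n}}^{\lambda_{s,n}}\frac{dy}{y-\lambda}.$$
Both sides have expansions up to $o(\lambda^{-3})$ as $\lambda\to i\infty$. Comparing the terms of order $\lambda^{-2}$ and $\lambda^{-3}$ we get
\begin{align}
\tr\big(c_1+\tfrac12c_0^2\big)&=\sum_nnI_n+\frac{M^2}2,\label{m1}\\
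\tr\big(c_2+c_0c_1+\tfrac13c_0^3\big)&=\sum_nn^2I_n+\sum_{n,k}\max(n,k)I_nI_k+\frac{M^3}3 .\label{m2}
\end{align}
Write $G=G^++c_0+G_-$ with $G_-=(G^+)^*$, and put $J=u^*Du$. Then $Lu=Du+uG^+$ and $DG=J-J^*$. Hence $c_1=\int(J+G_-G^+)$ and
\begin{align*}
\tr c_2&=\|Du\|^2+\int\tr\big(J^*G^++JG_-+G_-GG^+\big)\\
&=\|Du\|^2+\mathcal Q+\int\tr\big(J(G-c_0)+G_-GG^+\big).
\end{align*}
We have $\tr G^k=\rho^k$ and $\tr JG=\rho\,\bar u\cdot Du$. Expansion of $G^3$ gives
$$\int\tr\big(G_-GG^++c_0G_-G^+\big)+\frac13\tr c_0^3=\frac13\int\tr G^3 .$$
So the left sides of \eqref{m1} and \eqref{m2} are $\la Du,u\ra+\frac12\int\rho^2$ and $\mathcal F$. By \eqref{F} and the identity $2\max(n,k)=n+k+|n-k|$, we obtain $\mathcal P=\sum nI_n$ and $\mathcal E=\mathcal N(\gamma)$.

\end{document}
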